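\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\PGL}{\mathrm{PGL}}

\title{Algebraic Relations between Elliptic Hypergeometric Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{elliptic hypergeometric functions, transformation formulas, difference Galois groups}
\subjclass[2020]{33D67, 12H10, 39A06}

\begin{document}

\begin{abstract}
We determine all algebraic and differential relations between higher-order elliptic beta integrals with free parameters, with coefficients built from elliptic gamma functions. They follow from the contiguous relations, a determinant evaluation, Rains' duality and, for eight parameters, the $W(E_7)$ symmetry. The main step is an elliptic analogue of the Beukers--Heckman theorem. For every order and all nondegenerate values of the parameters we decide whether the Galois group of the elliptic hypergeometric equation is the full projective group. There are exactly three families of exceptions.
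\end{abstract}
\maketitle

\section{Introduction}

The tables of hypergeometric identities are long, and much work has gone into explaining them by a few symmetries. For basic hypergeometric series such an explanation was given by van de Bult and Rains \cite{vdBR}. They attached the classical series, up to the very-well-poised ${}_{10}\phi_9$, to the faces of one polytope. The transformations and three-term relations of these series then descend from identities for the elliptic beta integral
\[
I^m(t)=\int\frac{\prod_{r=0}^{2m+5}\Gamma(t_rz^{\pm1})}{\Gamma(z^{\pm2})}\frac{dz}{2\pi iz},\qquad \prod_r t_r=(pq)^{m+1}.
\]
(Their $E^m$ is $I^m$ times an explicit product.) The integral $I^0$ is a product of gamma functions \cite{Sp1}, and $I^1$ has a symmetry of type $E_7$ \cite{Sp2,R1}. For $m\geq2$ little is known, as remarked in \cite[\S3]{vdBR}. This leaves open whether the identities at the top of the hierarchy have all been found.

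Galois theory is the natural tool for such a question. The Galois groups of the ordinary hypergeometric equations were computed by Beukers and Heckman \cite{BH} and Katz \cite{Katz}, and those of the basic ones by Roques \cite{Roq}. At the elliptic level, Dreyfus and Roques \cite{DR} developed criteria for equations of order two. Arreche, Dreyfus and Roques \cite{ADR} proved that for $m=1$ and generic parameters the solutions of the elliptic hypergeometric equation are differentially transcendental. We know of no earlier result for higher orders, or on the independence of different integrals.

In this article we show that the known identities are complete. We assume throughout that $p^a\neq q^b$ for all integers $(a,b)\neq(0,0)$. Put $\Lambda=p^\Z q^\Z$, and write $a\equiv b$ if $a/b$ is a constant in $\Lambda$. For $\prod t_r=pq$, the integrals $I^m(t')$ with $t'\equiv t$ span the same space as the entries of a square matrix $Y(t)$ of size $m+1$, recalled in Section~\ref{secbeta}. It satisfies
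\begin{equation}\label{eqdet}
\det Y(t)=\text{const}\cdot\prod_{r<s}\Gamma(t_rt_s).
\end{equation}

Let $u\in(\C^*)^N$. Let $\F$ be the field generated by the coordinates $u_i$, the functions $\Gamma(cu^\alpha)$ with $c\in\C^*$ and $0\neq\alpha\in\Z^N$, and all their derivatives. A \emph{substitution of level $m$} is a map $t_r=c_ru^{\alpha_r}$, $0\leq r\leq2m+5$, from $(\C^*)^N$ \emph{onto} the hypersurface $\prod t_r=pq$. Put $W_1=W(E_7)$, and $W_m=S_{2m+6}\times\{\pm1\}$ for $m\geq2$. This group permutes the vectors $v=\pm(e_r+e_s)$, $r<s$, taken modulo $(1,\ldots,1)$. We write $t^v=(t_rt_s)^{\pm1}$. Two substitutions $t,t'$ are \emph{equivalent} if they have the same level $m$ and, for some $w\in W_m$, we have $t'^{\,v}\equiv t^{wv}$ for all $v$.

\begin{Theorem}\label{thmain}
Consider finitely many substitutions $t^{(i)}$ of levels $m_i\geq1$.
\begin{enumerate}
\item If $t^{(1)}$ and $t^{(2)}$ are equivalent, the entries of $Y(t^{(1)})$ and of $Y(t^{(2)})$ generate the same field over $\F$.
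\item Suppose the $t^{(i)}$ are pairwise inequivalent. Consider the entries of the matrices $Y(t^{(i)})$ and all their derivatives in the $2m_i+5$ free parameters. The ideal of polynomial relations over $\F$ between these functions is generated by the formulas \eqref{eqdet} and their derivatives.
\end{enumerate}
\end{Theorem}

Part (1) collects known identities, and part (2) says that there are no others. In particular, integrals belonging to inequivalent substitutions satisfy no algebraic differential relation at all. The theorem also covers the multivariate $BC$ integrals of type I in \cite{R1}, since these are minors of matrices $Y$.

The proof rests on the study of a one-parameter family. The inverse of $Y(cx,c/x,t_2,\ldots,t_{2m+5})$ solves a $q$-difference system in $x$, which we call the \emph{elliptic hypergeometric equation} of order $m+1$. Its coefficient matrix is elliptic up to a scalar, so it has a Galois group $G\subset\PGL_{m+1}(\C)$. Here we need no genericity assumption.

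\begin{Theorem}\label{thgal}
Let $m\geq1$ and $c^2\prod_{r\geq2}t_r=pq$. Assume that $c^2\not\equiv1$ and that $t_rt_s\not\equiv1$ for $2\leq r<s$. For $r\geq2$ let $y_r$ be the class of $ct_r$ in $\C^*/\Lambda$. Then $G$ is irreducible, and $G=\PGL_{m+1}$ except in the following cases.
\begin{itemize}
\item[(a)] $m\geq2$, $c^4\equiv1$, and the multiset of the $y_r$ is invariant under inversion. Then $G^\circ$ is $\mathrm{PSp}_{m+1}$ or $\mathrm{PSO}_{m+1}$.
\item[(b)] $m=2$, and the $y_r$ are the eight classes with $y^2=1$. Then $G^\circ$ is a torus.
\item[(c)] $m=1$, and four of the $y_r$ form a coset of a subgroup of order four in the group of these eight classes. Then $G^\circ$ is a torus.
\end{itemize}
Outside these cases, the only relations over $\F$ between the entries of $Y(cx,c/x,t_2,\ldots)$ and their derivatives in $x$ are those generated by \eqref{eqdet}.
\end{Theorem}

We write the equation as a map between vector bundles pulled back from two projective lines, a point of view due to Rains \cite{R3}. Irreducibility follows by counting zeros of determinants. The action of the symmetry $x\mapsto1/x$ at the eight classes with $y^2=1$ then shows that $G^\circ$ is irreducible, and the singularities of the equation provide one-parameter subgroups of $G$. The recognition of $G$ from such subgroups, and the use of Goursat's lemma, follow Katz \cite{Katz}. The treatment of derivatives is in the spirit of Hardouin and Singer \cite{HS}.

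Sections~\ref{secnot} and~\ref{secbeta} fix notation and recall the known identities. Section~\ref{secgal} contains the Galois theory that we need. Theorem~\ref{thgal} is proved in Section~\ref{seceq}, and Theorem~\ref{thmain} in Section~\ref{secrel}. Section~\ref{secex} spells out the case $m=1$, and Section~\ref{secbeyond} lists what remains open.

\section{Notation}\label{secnot}

We have $0<|p|,|q|<1$ and
\[
\theta(z)=\theta(z;p)=\prod_{j\geq0}(1-p^jz)(1-p^{j+1}/z),\qquad
\Gamma(z)=\prod_{j,k\geq0}\frac{1-p^{j+1}q^{k+1}/z}{1-p^jq^kz}.
\]
Thus $\Gamma(qz)=\theta(z;p)\Gamma(z)$ and $\Gamma(pz)=\theta(z;q)\Gamma(z)$. An argument with $\pm$ denotes the product over both signs. We always put $n=m+1$.

Let $E=\C^*/p^\Z$. The point $q\in E$ has infinite order. The \emph{norm} of a line bundle on $E$ is the product of the zeros of a meromorphic section divided by the product of its poles. It is a point of $E$. A line bundle of degree $0$ and norm different from $1$ has no nonzero sections.

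Let $\Theta_d=\Theta_d(p)$ be the space of holomorphic functions on $\C^*$ with $f(1/z)=f(z)$ and $f(pz)=(pz^2)^{-d}f(z)$. It is the space of sections of $\cO(d)$ on the projective line $E/(z\sim1/z)$. So it has dimension $d+1$, and each element is a constant times a product of $d$ functions $\theta(az^{\pm1})$. We fix bases of these spaces and of the spaces $\Theta_d(q)$.

\section{Elliptic beta integrals}\label{secbeta}

Let $\Delta(z;t)$ be the integrand of $I^m$. For $f\in\Theta_d(p)$, $g\in\Theta_e(q)$ and $\prod t_r=p^{n-e}q^{n-d}$, put
\[
\langle f,g\rangle_t=\int\Delta(z;t)f(z)g(z)\frac{dz}{2\pi iz}.
\]
The contour separates the points $t_rp^jq^k$, $j,k\geq0$, from their reciprocals. The integral extends to a meromorphic function of $t$, which is holomorphic where $t_rt_s\not\equiv1$ for all $r\neq s$ \cite[\S10]{R1}. For $d=e=0$ it gives $I^m$. For $d=e=m$, so that $\prod t_r=pq$, we let $Y(t)\colon\Theta_m(p)\to\Theta_m(q)^*$ be the corresponding linear map.

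\begin{Theorem}[\cite{R1}; see also \cite{Sp2,RS}]\label{thknown}
Formula \eqref{eqdet} holds with a nonzero constant. For $\prod t_r=(pq)^n$ we have
\begin{equation}\label{eqdual}
I^m(t)=\textup{const}\cdot\prod_{r<s}\Gamma(t_rt_s)\cdot\det\bigl(\langle f_i,g_j\rangle_{\sqrt{pq}/t}\bigr),
\end{equation}
where $f_i$ and $g_j$ run over bases of $\Theta_{m-1}(p)$ and $\Theta_{m-1}(q)$. For $w\in W(E_7)$, the quotient $I^1(wt)/I^1(t)$ is a product of factors $\Gamma(t_rt_s)^{\pm1}$.
\end{Theorem}

The first two statements are cases of the $BC$ transformation \cite[Theorem~3.1]{R1}, with the multiple integrals written as determinants as in \cite{RS}.

We now derive the contiguous relations (compare \cite{R2}) in the form that we need. With $w=q^{1/2}z$ we have
\begin{equation}\label{eqhalf}
\Delta(w;q^{1/2}t)=\Delta(z;t)\,\frac{\theta(w^{-2})\prod_r\theta(t_rz)}{\theta(z^2)}.
\end{equation}
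The map $g\mapsto\tilde g$, $\tilde g(z)=z^eg(q^{1/2}z)$, is an automorphism of $\Theta_e(q)$. For $\prod t_r=p$ put
\[
Q_t(z)=z^{-n-1}\prod_r\theta(t_rz),\qquad \rho_t(z)=\frac{z\,\bigl(Q_t(z)-Q_t(1/z)\bigr)}{\theta(z^2)}\in\Theta_n .
\]
For $g\in\Theta_m(q)$, formula \eqref{eqhalf} gives
\[
\langle\rho_t,\tilde g\rangle_t=2q^{1/2}\int\frac{\Delta(w;q^{1/2}t)\,g(w)}{w\,\theta(w^{-2})}\frac{dw}{2\pi iw}=0,
\]
since the integrand changes sign under $w\mapsto1/w$. So the pairing factors through $W(t)=\Theta_n/\C\rho_t$. If $\rho_t=0$, then $Q_t\in\Theta_{n+2}$, and so
\begin{equation}\label{eqpairs}
\text{the $t_r$ split into $n+2$ pairs, each with product in $p^\Z$.}
\end{equation}

For $\prod t_r=pq$, let $t^{[r]}$ be obtained from $t$ by dividing $t_r$ by $q$. Let
\[
B_r(t)\colon\Theta_m\to W(t^{[r]}),\qquad f\mapsto\theta(t_rz^{\pm1}/q)f .
\]
Evaluation at $z=t_r/q$ identifies the cokernel of $B_r(t)$ with the quotient of the ring of holomorphic functions of $t$ by $\rho_{t^{[r]}}(t_r/q)$. At this value of $z$ the term $Q(1/z)$ vanishes. Hence, wherever $\rho_{t^{[r]}}\neq0$,
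\begin{equation}\label{eqB}
\text{$B_r(t)$ has cyclic cokernel, and}\quad \det B_r(t)=\text{unit}\cdot\prod_{s\neq r}\theta(t_rt_s/q).
\end{equation}
Since $\Delta(z;t)=\theta(t_rz^{\pm1}/q)\Delta(z;t^{[r]})$, the map $Y(t)$ is $B_r(t)$ followed by a map depending only on $t^{[r]}$. Thus $\Phi=Y^{-1}$ satisfies
\begin{equation}\label{eqsys}
\Phi(\tilde t)=B_s(\tilde t)^{-1}B_r(t)\,\Phi(t)\qquad\text{if }\tilde t^{[s]}=t^{[r]}.
\end{equation}
Multiplying $t_r$ by $p$ and dividing $t_s$ by $p$ changes the matrices $B$ and the vector $\rho$ only by scalars. So the coefficients in \eqref{eqsys} are elliptic up to scalars. Interchanging $p$ and $q$ gives similar relations for $p$-shifts, acting on the other side of $Y$.

\begin{Proposition}\label{propcont}
Let $t$ be a substitution, or a family as in Theorem~\ref{thgal}. Let $t'\equiv ht$, where $h$ is a constant with $h^2\equiv1$. Then every integral $\langle f,g\rangle_{t'}$ is an $\F$-linear combination of the entries of $Y(t)$. Conversely, these entries are $\F$-linear combinations of integrals $I^m(t'')$ with $t''\equiv t$.
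\end{Proposition}

\begin{proof}
By \eqref{eqhalf} we have $\langle f,g\rangle_{q^{1/2}t}=\frac12\langle\hat f,\tilde g\rangle_t$, where
\[
\hat f(z)=\frac{z^{-e}\theta(q^{-1}z^{-2})f(q^{1/2}z)\prod_r\theta(t_rz)}{\theta(z^2)}+(z\leftrightarrow1/z)\in\Theta_{d+n+2}.
\]
Together with the same formula for $p^{1/2}$ and the change of variable $z\mapsto-z$, this reduces us to $h=1$. For $d\geq1$ we have $\Theta_d=\theta(t'_0z^{\pm1})\Theta_{d-1}+\theta(t'_1z^{\pm1})\Theta_{d-1}$, because the two factors have no common zero. Such a factor is absorbed by multiplying a parameter by $q$. Treating $g$ in the same way, we write $\langle f,g\rangle_{t'}$ in terms of integrals $I^m(t'')$. Dividing $t''_0$ by $(pq)^m$ expresses $I^m(t'')$ through the matrix $Y$ at a point congruent to $t$. Finally we use \eqref{eqsys} and its analogue for $p$. The matrices involved are invertible by \eqref{eqB}.
\end{proof}

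\section{Difference Galois groups}\label{secgal}

Let $K$ be the function field of $E^N$, and let $\Sigma\cong\Z^N$ be generated by the shifts $u_i\mapsto qu_i$. Then $K^\Sigma=\C$. A \emph{system} with values in a connected linear algebraic group $H$ is a compatible family of equations $\sigma\Phi=A_\sigma\Phi$, $\sigma\in\Sigma$, with $A_\sigma\in H(K)$. We use the following facts of Picard--Vessiot theory; see \cite{vdPS} for $N=1$ and \cite{AM} in general.

\begin{itemize}
\item[(G1)] A minimal nonempty closed subscheme $P\subset H_K$ preserved by the system is a torsor under a closed subgroup $G\subset H$, the Galois group. A homomorphism $H\to H'$ maps $G$ onto the Galois group of the image system. The group $G^\circ$ is unchanged by a finite extension of $K$ or by passing to a subgroup of finite index in $\Sigma$. If $G$ is finite, the system has a solution in a finite \'etale $K$-algebra with an action of $\Sigma$.
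\item[(G2)] If $H$ acts on a smooth quasi-projective variety $X$, the fixed points of $G$ correspond bijectively to the \emph{stable} points $\xi\in X(K)$, that is, those with $\sigma\xi=A_\sigma\xi$ for all $\sigma$.
\item[(G3)] Let $F\subset\Omega$ be fields with an action of $\Sigma$ and the same field of constants $C'$. If $\Phi\in H(\Omega)$ solves a system over $F$, its Zariski closure over $F$ is a torsor under a subgroup of $H_{C'}$.
\end{itemize}

\begin{Lemma}\label{lemgeneric}
Suppose that $G=H$ and that $H$ is perfect. Then a solution $\Phi$ which is meromorphic on $(\C^*)^N$ is a generic point of $H$ over $\F$.
\end{Lemma}

\begin{proof}
Let $\Omega$ be the field of meromorphic functions and $C'=\Omega^\Sigma$. The ring $K[H]$ has no nontrivial invariant ideals, and this persists under extension of constants. So $\Phi$ is generic over $KC'$.

The field $\F$ lies in a union of towers over $KC'$ in which each step $F\subset F(f)$ has either $\sigma f/f\in F$ for all $\sigma$, or $\sigma f-f\in F$ for all $\sigma$. Indeed, we adjoin in turn the $u_i$, the quotients $\theta(qy)/\theta(y)$, the $\theta(y)$, the $\Gamma(y)$, and the successive derivatives of $\log\theta(y)$ and $\log\Gamma(y)$, where $y=cu^\alpha$. Suppose $\Phi$ is generic over $F$. By (G3), the closure of $(\Phi,f)$ is a torsor under a subgroup of $H\times\mathbb G_m$ or $H\times\mathbb G_a$ which maps onto $H$. Taking commutators, we see that this subgroup contains $H\times1$. So $\Phi$ is generic over $F(f)$.
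\end{proof}

Now let $H=\PGL_n$. Let $D$ be a prime divisor of $E^N$ whose translates under some $\sigma\in\Sigma$ are distinct. The matrix $\hat A=\sigma^{-j}(A_{\sigma^{2j}})$ carries $\sigma^{-j}\Phi$ to $\sigma^j\Phi$. Along $D$ we can write $\hat A=g_1\operatorname{diag}(s^{\mu_1},\ldots,s^{\mu_n})g_2$, where $s$ is a local equation of $D$ and $g_1,g_2$ are regular and invertible. The multiset $\mu$, taken up to adding a constant, is independent of $j$ for large $j$. We call it the \emph{type} of the system at $(D,\sigma)$, and we call it trivial if all $\mu_i$ are equal. It is invariant under gauge transformations in $\PGL_n(K)$, since a rational matrix is regular and invertible along all but finitely many divisors.

\begin{Lemma}\label{lemtype}
Let $N=1$ and let $G\subset\PGL_n$ be reductive.
\begin{enumerate}
\item For each type $\mu$, the group $G^\circ$ has a cocharacter whose weights are a nonzero multiple of $\mu$.
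\item If all types are trivial, then $G^\circ$ is a torus.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose $X\in P(\bar K)$, and extend $\sigma$ and the valuation at $D$ to $\bar K$. Since $X$ is defined over a finite extension of $K$, the matrices $\sigma^{\pm j}X$ are regular and invertible at this valuation for large $j$. Hence $(\sigma^jX)^{-1}\hat A\,\sigma^{-j}X\in G(\bar K)$ has the same elementary divisors as $\hat A$. After multiplication by a constant element it lies in $G^\circ(\C((s^{1/e})))$ for some $e$. The Cartan decomposition of this group gives the cocharacter.

(2) At each point of $E$, transport the standard lattice in $\mathfrak{pgl}_n(K)$ from far along the orbit of $q$. Since the types are trivial, this changes the standard lattice at only finitely many points. We obtain a vector bundle on $E$ to which translation by $q$ lifts. Every invariant subbundle has degree $0$, because its determinant is invariant under a translation of infinite order.

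Suppose that the semisimple part $\mathfrak d$ of $\operatorname{Lie}G$ is nonzero. By (G2) it defines an invariant subbundle $\mathcal V$. The maximal destabilizing subbundle of $\mathcal V$ is invariant, so $\mathcal V$ is semistable of degree $0$. By \cite{At} it contains a line bundle $\ell$ of degree $0$. Translation acts on $\operatorname{Hom}(\ell,\mathcal V)$, and an eigenvector gives a stable line. So $\mathfrak d$ contains a line preserved by $G$, which is impossible.
\end{proof}

Let $\mathcal D$ be a space of constant linear combinations of the $u_i\partial/\partial u_i$. The jets of order $l$ of $\Phi$ in the directions $\mathcal D$ solve a system with values in $H_l=\PGL_n(\C[\epsilon]/\mathfrak m^{l+1})$. Here there are $\dim\mathcal D$ variables $\epsilon$, and $\mathfrak m$ is the ideal they generate. The group $H_l$ is connected and perfect.

\begin{Lemma}\label{lemjets}
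Suppose that $G=\PGL_n$, and that each nonzero $\partial\in\mathcal D$ is transversal to a divisor at which some type is nontrivial. Then the system of jets has Galois group $H_l$ for all $l$.
\end{Lemma}

\begin{proof}
Let $\fg=\mathfrak{pgl}_n$, and first let $l=1$. The Galois group meets $\fg\otimes\mathfrak m/\mathfrak m^2$ in a submodule $\fg\otimes U$. Suppose $U$ is a proper subspace. Then for some $\partial\neq0$ the system of first jets in the direction $\partial$ has a Levi subgroup of $\PGL_n\ltimes\fg$ as its Galois group. Such a subgroup fixes a point of the affine space $\fg$. By (G2) there is $C\in\fg(K)$ with $\sigma C=\partial A_\sigma A_\sigma^{-1}+A_\sigma CA_\sigma^{-1}$ for all $\sigma$. Hence
\[
\sigma^jC=\partial\hat A\,\hat A^{-1}+\hat A\,(\sigma^{-j}C)\,\hat A^{-1}.
\]
For large $j$ the matrices $\sigma^{\pm j}C$ are regular along $D$. Conjugate the equation by $g_1$. The diagonal entries on the right become $\mu_i\,\partial s/s$ plus regular terms. So $\mu$ is trivial whenever $\partial$ is transversal to $D$, a contradiction.

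For general $l$, the Lie algebra of the Galois group maps onto $\fg\otimes\C[\epsilon]/\mathfrak m^2$. Since $[\fg,\fg]=\fg$, iterated commutators generate each $\fg\otimes\mathfrak m^j/\mathfrak m^{j+1}$.
\end{proof}

\section{The elliptic hypergeometric equation}\label{seceq}

In this section $t=(cx,c/x,t_2,\ldots,t_{2n+3})$ is as in Theorem~\ref{thgal}. By \eqref{eqB} and \eqref{eqsys}, multiplying the parameters by elements of $\Lambda$ amounts to a gauge transformation. We may multiply $t_2,t_3,\ldots$ by arbitrary elements of $\Lambda$ and compensate in $t_0$. This multiplies $c$, $x$ and all $y_r$ by a common class of order at most two, which does not affect the conditions in the theorem. So we may assume that
\begin{equation}\label{eqnorm}
t_r=t_s\quad\text{whenever }t_r\equiv t_s,\quad r,s\geq2 .
\end{equation}

Let $\pi_0\colon E\to P_0$ and $\pi_1\colon E\to P_1$ be the quotients by $x\mapsto1/x$ and by $x\mapsto1/(qx)$. Both are projective lines, and $\pi_0^*\cO(1)$ and $\pi_1^*\cO(1)$ have degree $2$ and norm $\equiv1$. Let $\cW_0=\Theta_m\otimes\cO$ on $P_0$. The vector $\rho_{t^{[1]}}$ defines a map $\cO(-1)\to\Theta_n\otimes\cO$ on $P_1$. It vanishes nowhere, since one of the pairs in \eqref{eqpairs} would avoid the indices $0$ and $1$. Its cokernel is a vector bundle $\cW_1$ of rank $n$. Put $B(x)=B_1(t)$. Then
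\[
B\colon\pi_0^*\cW_0\to\pi_1^*\cW_1\otimes\cN ,
\]
where $\cN$ is the line bundle with sections $x\mapsto\theta(cz^{\pm1}/(qx))$. It has degree $2$ and norm $\equiv c^2$. By \eqref{eqB}, the zeros of $\det B$ are the $2n+2$ points $x_r=ct_r/q$, $r\geq2$, and $x_r\equiv y_r$. The equation \eqref{eqsys} reads
\[
\Phi(qx)=A(x)\Phi(x),\qquad A(x)=B(1/(qx))^{-1}B(x).
\]
Since $A(1/(qx))=A(x)^{-1}$, the reflection $x\mapsto1/x$ permutes the stable subspaces. We call a stable subspace \emph{symmetric} if it is fixed by this reflection.

\begin{Lemma}\label{lempencil}
Let $\cU_0,\cU_1$ be vector bundles of rank $k\geq1$ on $P_0,P_1$, and let $\beta\colon\pi_0^*\cU_0\to\pi_1^*\cU_1\otimes\cN$ be injective. Then $\det\beta$ has an even number of zeros, at least $2k$. If it has exactly $2k$, two of them have product $\equiv c^2$.
\end{Lemma}

\begin{proof}
Write $\cU_0=\bigoplus\cO(a_j)$ and $\cU_1=\bigoplus\cO(b_i)$, with both sequences decreasing. The entry $(i,j)$ of $\beta$ is a section of a line bundle of degree $2(b_i-a_j+1)$ and norm $\equiv c^2$. As $c^2\not\equiv1$, it vanishes unless $b_i\geq a_j$. Since $\det\beta\neq0$, it follows that $b_i\geq a_i$ for all $i$. The number of zeros is $2\sum(b_i-a_i+1)\geq2k$.

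If equality holds, then $b_i=a_i$ for all $i$, and $\beta$ is block triangular. The entries of the first diagonal block lie in the two-dimensional space of sections of one line bundle of degree $2$. The determinant of this block is a binary form in two such sections. So it is a product of such sections, and each has two zeros with product $\equiv c^2$.
\end{proof}

\begin{Proposition}\label{propsym}
There is no proper nonzero symmetric stable subspace.
\end{Proposition}

\begin{proof}
Such a subspace $S$, of dimension $k$, descends to a subbundle of $\cW_0$. Stability and symmetry show that $B(x)S(x)$ is invariant under $x\mapsto1/(qx)$, so it descends to a subbundle of $\cW_1$. Apply Lemma~\ref{lempencil} to these subbundles and to the quotients. The two determinants have at least $2k$ and $2(n-k)$ zeros, and $2n+2$ zeros together. So equality holds for one of them. Then $x_rx_s\equiv c^2$ for some $r\neq s$, that is, $t_rt_s\equiv1$. This was excluded.
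\end{proof}

We next describe the equation along one orbit. Fix $x_0\in E$ and put $s=\log(x/x_0)$. Consider the infinite chain
\[
\cdots\longrightarrow\cW_1(x/q)\longleftarrow\cW_0(x)\longrightarrow\cW_1(x)\longleftarrow\cW_0(qx)\longrightarrow\cdots ,
\]
in which the arrows to the right are $B(q^jx)$ and those to the left are $B(q^{-j-1}/x)$. The arrows are isomorphisms over $\C((s))$. We use them to regard all terms as $\C[[s]]$-lattices in one vector space. Let $\kappa$ and $\kappa'$ be the numbers of indices $r$ with $y_r\equiv x_0$ and with $y_r\equiv1/x_0$. By \eqref{eqnorm} and \eqref{eqB}, at most one arrow in each direction is not an equality. These arrows have cyclic cokernels of lengths $\kappa$ and $\kappa'$.

So the chain consists, from left to right, of three lattices $M_-,M_0,M_+$, possibly equal. The lattice $M_0$ contains both of the others or is contained in both, with cyclic quotients. Therefore $M_\pm/(M_+\cap M_-)$ is cyclic, and
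\begin{equation}\label{eqtype}
\text{the type at $x_0$ is }(a,0,\ldots,0,-b),\quad a,b\geq0,\quad |a-b|=|\kappa-\kappa'|.
\end{equation}

Call the eight classes with $y^2\equiv1$ \emph{mirrors}. Each has a representative $x_0$ which is a ramification point of $\pi_0$ or $\pi_1$. For such a point, $s\mapsto-s$ reverses the chain and fixes one term, which is $M_0$. It acts by a semilinear involution $J$ which interchanges $M_+$ and $M_-$, and $M_0$ has a basis of $J$-invariant vectors. Let $M$ be that one of $M_++M_-$ and $M_+\cap M_-$ which lies between $M_+$ and $M_0$. It is preserved by $J$, and it differs from $M_0$ by a cyclic module. So $M/sM$ has a subspace or a quotient of dimension at least $n-1$ on which $J$ is trivial. We conclude:
\begin{equation}\label{eqmirror}
\begin{gathered}
\text{$J$ has at most one eigenvalue $-1$ on $M/sM$,}\\
\text{and it has none unless the mirror is one of the $y_r$.}
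\end{gathered}
\end{equation}

\begin{Proposition}\label{propprim}
The group $G$ is irreducible. The group $G^\circ$ is irreducible except possibly in cases {\rm(b)} and {\rm(c)}.
\end{Proposition}

\begin{proof}
Write $x=e^{2\pi i\xi}$, $p=e^{2\pi i\tau}$, $q=e^{2\pi i\eta}$ and $L=\Z+\Z\tau+\Z\eta$. The mirrors are the points $\lambda/2$ with $\lambda\in L/2L$. The group $L$ acts on meromorphic functions $\varphi(\xi)$ with values in $\operatorname{End}\Theta_m$. Here $1$ and $\tau$ act by translation, and $\eta$ acts by $\varphi\mapsto A^{-1}\varphi(\xi+\eta)A$. Put $\varphi^\iota(\xi)=\varphi(-\xi)$.

Suppose that $L$ acts on $\varphi$ through a character $\chi$ of finite order. Then $\varphi$ has finitely many poles on a finite cover of $E$, so it is holomorphic far along each orbit. Hence it preserves $M_+$, $M_-$ and $M$. At the mirror $\lambda/2$ we have, on $M/sM$,
\begin{equation}\label{eqJ}
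J\varphi J=\chi(\lambda)\,\varphi^\iota .
\end{equation}

Suppose $S$ is a proper nonzero stable subspace, with reflection $S'$. Then $S\cap S'$ and $S+S'$ are symmetric, so $S$ and $S'$ are complementary by Proposition~\ref{propsym}. Let $\varphi$ be $1$ on $S$ and $-1$ on $S'$. Then $\chi=1$ and $\varphi^\iota=-\varphi$. By \eqref{eqJ}, at each mirror $J$ interchanges two spaces of dimension $n/2$. By \eqref{eqmirror}, $n=2$ and all eight mirrors occur among the six $y_r$. This is impossible, so $G$ is irreducible.

Now suppose $G^\circ$ is reducible. As $G$ is reductive, $G^\circ$ commutes with a non-scalar matrix. By (G1) and (G2), the system for endomorphisms has a non-scalar solution in a finite \'etale algebra. The branch locus of this algebra is finite and invariant under $q$, so it is empty. Its components are therefore curves isogenous to $E$, and we get a non-scalar $\varphi$ fixed by a subgroup of finite index in $L$. By Schur's lemma, the functions fixed by all of $L$ are constant scalars. So there is $\varphi\neq0$ on which $L$ acts by a character $\chi$ of order $d\geq2$.

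The kernel of $\varphi$ is stable, so $\varphi$ is invertible. Both $\varphi^d$ and $\varphi^\iota\varphi$ are constant scalars, and we normalize $\varphi^\iota=\varphi^{-1}$. The coefficients of the characteristic polynomial of $\varphi$ have a non-discrete group of periods, so they are constant. They transform by powers of $\chi$. Hence the eigenvalues of $\varphi$ form one coset of the $d$th roots of unity, each with multiplicity $n/d$. By \eqref{eqJ}, $J$ maps the eigenspace for $\alpha$ to that for $\chi(\lambda)/\alpha$.

If $d$ is even, then at four of the mirrors, forming a coset of a subgroup of index two, $J$ fixes no eigenspace. There it has $n/2$ eigenvalues $-1$. By \eqref{eqmirror}, $n=2$ and we are in case (c). If $d$ is odd, then at each mirror $J$ fixes exactly one eigenspace. So it has at least $n(d-1)/(2d)$ eigenvalues $-1$. By \eqref{eqmirror}, $n=d=3$ and we are in case (b).
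\end{proof}

\begin{Proposition}\label{proplist}
Suppose that $G^\circ$ is irreducible and $G\neq\PGL_n$. Then $G^\circ$ is $\mathrm{PSp}_n$ or $\mathrm{PSO}_n$, and the conditions of case {\rm(a)} hold.
\end{Proposition}

\begin{proof}
The group $G^\circ$ is semisimple, so $n\geq3$. Let $\mathfrak h\subset\mathfrak{sl}_n$ be its Lie algebra. By Lemma~\ref{lemtype} and \eqref{eqtype}, $\mathfrak h$ contains, up to a scalar matrix, some $X=\operatorname{diag}(a,0,\ldots,0,-b)$ with $a,b\geq0$ not both zero. We use two theorems of Kostant \cite[Theorems~1.1 and~1.2]{Katz} on irreducible semisimple subalgebras of $\mathfrak{sl}_n$. If such a subalgebra contains $\operatorname{diag}(n-1,-1,\ldots,-1)$, it is $\mathfrak{sl}_n$. If it contains $\operatorname{diag}(1,0,\ldots,0,-1)$, it is $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ or $\mathfrak{so}_n$.

The first theorem excludes $ab=0$. If $a$ and $b$ are positive and distinct, then $\operatorname{ad}\operatorname{diag}(1,0,\ldots,0)$ is a polynomial in $\operatorname{ad}X$. It is then a derivation of $\mathfrak h$, hence inner, and the first theorem applies again. So $a=b$ for every type. By the second theorem $G^\circ$ is $\mathrm{PSp}_n$ or $\mathrm{PSO}_n$. By \eqref{eqtype} we have $\kappa=\kappa'$ on every orbit, so the multiset of the $y_r$ is invariant under inversion.

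It remains to prove that $c^4\equiv1$. By (G2) there is a unique stable line of bilinear forms, and they are nondegenerate. By uniqueness this line is symmetric. So it is spanned by a nowhere vanishing form $b_0$ on $\cW_0$, with values in a line bundle on $P_0$. Its image under $B$ is likewise spanned by a nowhere vanishing form $b_1$ on $\cW_1$. Then $B^*b_1=fb_0$, where $f$ is a meromorphic section of a line bundle of norm $\equiv c^4$. This section is a unit wherever $B$ is invertible.

In the chain at $x_0$, each of $M_-,M_0,M_+$ now carries a form not divisible by $s$, defined up to a unit. These forms are proportional. Those on $M_\pm$ are perfect, since $b_0$ is perfect far along the orbit. As $\kappa=\kappa'$, the lattices $M_+$ and $M_-$ have the same index relative to $M_0$. So their forms agree up to a unit, and $f$ has the same order $e$ at the two singular arrows. If $x_0$ is not a mirror, the classes of $x_0$ and $1/x_0$ therefore contribute a factor $\equiv1$ to the norm of $f$.

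If $x_0$ is a mirror, its contribution is $\equiv x_0^e$, and we must show that $e$ is even. The forms on $M_+$ and $M_0$ differ by $s^{\pm e}$. If $M_0\subset M_+$, the perfect form on $M_+$ has rank at least $n-2>0$ on $M_0/sM_0$, so $e=0$. If $M_0\supset M_+$, the same argument applies to the dual lattices. It shows that the inverse of the form on $M_0$ has order $\pm e$ on the dual of $M_0$. In a $J$-invariant basis this inverse is an even function of $s$, so $e$ is even. Hence the norm of $f$ is $\equiv1$, and $c^4\equiv1$.
\end{proof}

For the converse we use Lemma~\ref{lemgeneric}. If $G=\PGL_n$, then $Y$ is a generic point over $\F$ of the hypersurface \eqref{eqdet}.

\begin{Proposition}\label{propconv}
In each of the cases {\rm(a)}, {\rm(b)} and {\rm(c)} we have $G\neq\PGL_n$. In cases {\rm(b)} and {\rm(c)} the group $G^\circ$ is a torus.
\end{Proposition}

\begin{proof}
(a) Let $t^\circ$ be $t$ with $t_0$ multiplied by $(pq)^m$. Then $I^m(t^\circ)$ is a nonzero linear form in the entries of $Y(t)$. Put $h=\sqrt{pq}/c^2$, so that $h^2\equiv1$. The conditions of (a) show that $\sqrt{pq}/t^\circ\equiv ht$ up to a permutation. By \eqref{eqdual} and Proposition~\ref{propcont}, $I^m(t^\circ)$ is also a form of degree $m$ in the entries of $Y(t)$. The hypersurface \eqref{eqdet} is invariant under multiplication by $n$th roots of unity, and $m-1$ is not divisible by $n$. So these two forms cannot agree on it, and $Y$ is not generic.

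(b) The only singular orbits are the mirrors, and there $\kappa=1$. Then $M_+$ is determined by a subspace of $M_0/sM_0$ or $s^{-1}M_0/M_0$, on which $J$ acts by a scalar. So $M_+=M_-$, all types are trivial, and Lemma~\ref{lemtype} applies.

(c) Let the four classes be $y_2,\ldots,y_5$. Their product is trivial. So we can choose $t^\circ\equiv t$, with $t^\circ_0=cx$, $t^\circ_1=c/x$ and $\prod t^\circ_r=(pq)^2$, such that
\[
(ct^\circ_r)^2=pq\,p^{a_r}q^{b_r}\quad(2\leq r\leq5),\qquad \sum a_r=\sum b_r=0 .
\]
Then $\prod_{r=2}^5ct^\circ_r=(pq)^2$ and $t^\circ_6t^\circ_7=c^2$. As the four classes are distinct, the pairs $(a_r,b_r)$ are not all congruent modulo $2$. After relabelling, and interchanging $p$ and $q$ if necessary, we may take $(b_2,\ldots,b_5)=(1,-1,0,0)$.

For a partition of the parameters into two quadruples, $W(E_7)$ contains the map $t_r\mapsto\sqrt T/t_r$, where $T$ is the product of the quadruple containing $t_r$ \cite{Sp2,R1}. Take the quadruples $\{2,3,4,5\}$ and $\{0,1,6,7\}$. Up to a permutation, the image of $t^\circ$ is the vector $t^\bullet$ obtained by dividing $t^\circ_r$ by $p^{a_r}q^{b_r}$ for $2\leq r\leq5$. So $I^1(t^\circ)/I^1(t^\bullet)\in\F$.

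Let $t'$ be $t^\circ$ with $t^\circ_2$ divided by $pq$. Dividing $t^\bullet_3$ by $pq$ gives a $p$-shift of $t'$, and such a shift acts only on the $\Theta_1(q)$ side of $Y$. So $I^1(t^\circ)=\langle f,g\rangle_{t'}$ and $I^1(t^\bullet)=\langle f',g'\rangle_{t'}$, with $g,g'\neq0$, $f=\theta(t^\circ_2z^{\pm1}/q)$ and $f'=\theta(t^\circ_3z^{\pm1})$. These two functions are linearly independent, since $t_2\not\equiv t_3^{\pm1}$. We obtain a nontrivial linear relation between the entries of $Y$, so $G\neq\PGL_2$. A proper reductive subgroup of $\PGL_2$ has a torus as its identity component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thgal}]
In case (b) we have $c^6\equiv\prod y_r\equiv1$. So (a) and (b) cannot both hold, as $c^2\not\equiv1$. The statements about $G$ now follow from Propositions~\ref{propprim}, \ref{proplist} and~\ref{propconv}.

If $G=\PGL_n$, some type is nontrivial by Lemma~\ref{lemtype}. By Lemmas~\ref{lemjets} and~\ref{lemgeneric}, the jet of order $l$ of $Y$ is projectively generic over $\F$. The formula \eqref{eqdet} and its first $l$ derivatives define a smooth irreducible variety which is finite over $H_l$. The jet of $Y$ is thus its generic point.
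\end{proof}

\section{Relations between different integrals}\label{secrel}

\begin{proof}[Proof of Theorem~\ref{thmain}{\rm(1)}]
If $t'_rt'_s\equiv t_rt_s$ for all $r\neq s$, then $t'\equiv ht$ for a constant $h$ with $h^2\equiv1$, and Proposition~\ref{propcont} applies. In general we combine this with a permutation and \eqref{eqdual} if $m\geq2$, or with the $W(E_7)$ symmetry if $m=1$. This expresses the entries of each matrix as polynomials in those of the other.
\end{proof}

Each substitution $t$ pulls \eqref{eqsys} back to a system on $E^N$ with values in $\PGL_n$. We determine its Galois group and its types.

\begin{Lemma}\label{lemfull}
This system has Galois group $\PGL_n$.
\end{Lemma}

\begin{proof}
A proper subgroup of $\PGL_n$ acts reducibly on some irreducible representation $V$ of $\PGL_n$. We can take the adjoint representation if the subgroup is infinite, and any sufficiently large one otherwise. So if the lemma fails, $V\otimes K$ has a proper nonzero stable subspace.

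Choose $\beta\in\Z^N$ such that along the curves $u=u_0z^\beta$ the parameters $t_0$ and $t_1$ are multiplied by $z^d$ and $z^{-d}$, with $d>0$, and the others are constant. For very general $u_0$ the subspace restricts to a proper nonzero stable subspace on this curve. The restricted system is the $d$th iterate of an elliptic hypergeometric equation, pulled back by an isogeny. Its parameters satisfy none of the exceptional conditions of Theorem~\ref{thgal}. By (G1) its group is $\PGL_n$, a contradiction.
\end{proof}

\begin{Lemma}\label{lemtypes}
Let $D$ be a prime divisor of $E^N$ with distinct translates under $\sigma$. If $t_rt_s\in\Lambda$ on $D$ for some $r<s$, and $\sigma$ multiplies $t_rt_s$ by $q^a$, then the type at $(D,\sigma)$ is $(\operatorname{sgn}a,0,\ldots,0)$, up to a sign that does not depend on $t$, $D$ or $\sigma$. Otherwise the type is trivial.
\end{Lemma}

\begin{proof}
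Write $\hat A$ as a product of steps \eqref{eqsys}. By \eqref{eqpairs}, the vectors $\rho$ vanish only in codimension at least two. So by \eqref{eqB} the steps can be singular along $D$ only if some $t_rt_s\in\Lambda$ on $D$. The pair $r,s$ is then unique, because the vectors $e_r+e_s$ are pairwise non-proportional modulo $(1,\ldots,1)$. Also $a\neq0$, since the translates of $D$ are distinct.

For large $j$, the product $t_rt_s$ on $D$ moves from a large negative to a large positive power of $q$ modulo $p^\Z$, or conversely. We first make the steps that leave $t_rt_s$ unchanged. They are regular and invertible along $D$. We then change $t_rt_s$ monotonically by shifting $t_r$ against a third parameter. By \eqref{eqB} exactly one matrix $B_r$ in the product is singular along $D$, and its determinant has a simple zero. It occurs with an exponent $\pm1$ determined by the sign of $a$.
\end{proof}

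\begin{Proposition}\label{proppair}
If $t$ and $t'$ are inequivalent substitutions, the sum of their systems has Galois group $\PGL_n\times\PGL_{n'}$.
\end{Proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lemfull} and Goursat's lemma, $n=n'$ and the group is the graph of an automorphism $\psi$ of $\PGL_n$. Apply (G2) to the quotient of $\PGL_n\times\PGL_n$ by this graph. We find that the second system is gauge equivalent to the image of the first under $\psi$. So the types of the two systems are equal if $\psi$ is inner, and opposite otherwise.

By Lemma~\ref{lemtypes}, the sets $\{u:t_rt_s\in\Lambda\}$ and $\{u:t'_rt'_s\in\Lambda\}$ have the same union. Components belonging to different pairs of one substitution are not parallel. So each set of the first family is equal to one of the second. A set $\{u:cu^\alpha\in\Lambda\}$ determines the monomial $cu^\alpha$ up to inversion and multiplication by $\Lambda$. Indeed, it is a coset of the group $\{u:u^\alpha\in\Lambda\}$, and this group determines $\pm\alpha$ because the $d$th roots of elements of $\Lambda$ form a group containing $\Lambda$ with index $d^3$.

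Hence there is a permutation $w$ of the vectors $v=\pm(e_r+e_s)$ with $t'^{\,v}\equiv t^{wv}$. Both substitutions are surjective, so $w$ is induced by a linear map. This map is orthogonal, because it preserves $\sum v\otimes v$, which is a multiple of the standard form.

If $m=1$, the $v$ are the $56$ minuscule weights of $E_7$, so $w\in W(E_7)$. If $m\geq2$, the types $(1,0,\ldots,0)$ and $(-1,0,\ldots,0)$ are different. By Lemma~\ref{lemtypes}, $w$ or $-w$ then permutes the vectors $e_r+e_s$. It preserves inner products, and hence the property that two pairs meet. Such a permutation of the pairs in a set of at least five elements is induced by a permutation of the set. So $w\in W_m$ in both cases, and the substitutions are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}{\rm(2)}]
A subgroup of a product of nonabelian simple groups which maps onto every pair of factors is the whole product. By Proposition~\ref{proppair}, the sum of the systems therefore has Galois group $\prod_i\PGL_{n_i}$.

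For each $i$, choose a space $\mathcal D_i$ of constant vector fields which $t^{(i)}$ maps isomorphically onto the tangent space of the parameter torus. A nonzero $\partial\in\mathcal D_i$ acts nontrivially on some $t_rt_s$. So Lemmas~\ref{lemjets} and~\ref{lemtypes} show that the jets of order $l$ of the $i$th system have the full group $H^{(i)}_l$.

Let $\mathfrak h$ be the Lie algebra of the Galois group of all these jets together. It has a Levi subalgebra $\bigoplus\fg_i$, with $\fg_i$ mapping onto the $i$th factor of $\bigoplus\mathfrak{pgl}_{n_i}$. For $j\neq i$, the image of $\fg_i$ in $\operatorname{Lie}H_l^{(j)}$ lies in the nilradical, so it is zero. Hence the ideal of $\mathfrak h$ generated by $\fg_i$ lies in $\operatorname{Lie}H_l^{(i)}$. It is all of $\operatorname{Lie}H_l^{(i)}$, since $\mathfrak h$ maps onto this algebra, which is generated as an ideal by a Levi subalgebra. So the Galois group is $\prod_iH^{(i)}_l$.

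By Lemma~\ref{lemgeneric}, the jets of the $Y(t^{(i)})$ form a generic point of this group over $\F$. The formulas \eqref{eqdet} and their derivatives of order at most $l$ define a smooth irreducible variety which is finite over it. So they generate the ideal of relations.
\end{proof}

\section{An example: the case $m=1$}\label{secex}

Let $t_0,\ldots,t_7$ be free parameters with product $(pq)^2$. Consider the integrals obtained from $I^1(t)$ by shifts in $\Lambda$ and by the action of $W(E_7)$. By Theorem~\ref{thmain} they span a space of dimension exactly four over $\F$. A basis satisfies one quadratic relation, namely \eqref{eqdet}, and no other. The $q$-contiguous and $p$-contiguous relations, whose limits are studied in \cite{vdBR}, come from the two tensor factors of this space.

Now take a constant $a\notin\Lambda$ and the three functions
\[
I^1(t),\qquad I^1(at_0,t_1/a,t_2,\ldots,t_7),\qquad I^1\bigl(t_0^2/(pq)^2,t_1^2,\ldots,t_7^2\bigr).
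\]
They belong to inequivalent substitutions. So these functions and all their derivatives in seven free parameters are algebraically independent over $\F$. In particular there is no duplication formula with free parameters. In the same way, no $I^m$ with free parameters can be expressed algebraically through substitutions of other levels. For $m\geq2$ there is no analogue of the $W(E_7)$ transformation.

\section{Going beyond free parameters}\label{secbeyond}

When the parameters are restricted to a smaller torus, new identities can appear. Theorem~\ref{thgal} finds all cases in which the Galois group drops along a curve on which only the ratio of two parameters varies. In case (a) we have not determined which of the two groups occurs when $m+1$ is even. We also do not classify the other subtori on which the group drops, or on which two inequivalent systems become isomorphic. The quadratic transformations mentioned in \cite{vdBR} belong to this further problem.

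Finally, our results concern the elliptic level, with $p^a\neq q^b$. Algebraic independence need not survive the limit $p\to0$. So a corresponding completeness theorem for the basic hypergeometric functions on the faces of the polytope of \cite{vdBR} requires a separate argument.

\end{document}
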